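\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\pr}{\mathbb{P}}
\DeclareMathOperator{\ex}{\mathbb{E}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{On the Gaps Between the Lyapunov Exponents of the Anderson Model on a Strip with Arbitrary Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Anderson model on a strip of width $W$ we show that any two consecutive Lyapunov exponents differ by at least $\exp(-CW^{A})$, where $A$ is an absolute constant. This holds at every energy and for every non-degenerate single-site distribution with a logarithmic moment. In particular it bounds explicitly the localization length of all eigenfunctions of the Anderson--Bernoulli model on a strip. We also show that the sum of the non-negative exponents is at least $cW$, which is the correct order.
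\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be the random operator on $l^2(\Z\times\{1,\ldots,W\})=l^2(\Z,\mathbb{C}^W)$ given by
\[
(H\Psi)_n=-\Psi_{n-1}-\Psi_{n+1}+S_n\Psi_n,\qquad S_n=\diag(V_{(n,1)},\ldots,V_{(n,W)})-U_n,
\]
where the $V_{(n,y)}$ are independent with a common distribution $\mu$ that is not a point mass. Except in Theorem~\ref{thm:sum}, we take $U_n=U$ to be the adjacency matrix of the path $\{1,\ldots,W\}$, so that $H$ is the Anderson model on a strip. Solutions of $H\Psi=E\Psi$ are propagated by the symplectic matrices
\[
T_N^E=\prod_{k=N}^{1}\begin{bmatrix}S_k-E&-I\\ I&0\end{bmatrix}.
\]
We write $\sigma_1\ge\sigma_2\ge\ldots$ for singular values. If $\ex\log^+\norm{S_1}<\infty$, then $N^{-1}\log\sigma_i(T_N^E)$ converges, almost surely and in the mean, to the Lyapunov exponent $\gamma_i^E$, and $\gamma^E_{2W+1-i}=-\gamma_i^E$.

By the theorem of Goldsheid and Margulis \cite{GM89} the exponents are distinct, and hence $\gamma_W^E>0$. This is the starting point for localization on the strip with singular potentials \cite{KLS90}. For compactly supported $\mu$, Macera and Sodin \cite{MS22} showed that almost surely the spectrum is pure point and every eigenpair satisfies
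\begin{equation}\label{eq:MS}
\limsup_{|n|\to\infty}|n|^{-1}\log\norm{\Psi_n}\le-\gamma_W^E .
\end{equation}
These results give no information on the dependence of the exponents on $W$. One expects $\gamma_W^E\ge cW^{-1}$.

When $\mu$ has a bounded density, Bourgain \cite{Bou13} proved that $\gamma_W^E\ge\exp(-CW(\log W)^4)$; see \cite{BGV15} for another approach. He pointed out that the Bernoulli model is not covered, mainly because it lacks a quantitative Wegner estimate. Binder, Goldstein and Voda \cite{BGV14} obtained $\gamma_1^E+\ldots+\gamma_W^E\ge cW^{-\eps}$ for bounded densities, under a variance hypothesis which they verified for densities with large enough tails. Schulz-Baldes \cite{Sch04} treated disorder that is small in terms of $W$. As for the gaps between the exponents, Drogin \cite{Dro26} recently showed that they are at least $cW^{-1}$ when the $S_n$ are GOE matrices. His method requires products of transfer matrices to have a smooth density on the symplectic group, which never happens for discrete $\mu$.

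Our main result is an effective form of the Goldsheid--Margulis theorem for the Anderson model. It assumes no regularity of $\mu$ and excludes no energies.

\begin{theorem}\label{thm:main}
Let $E_0>0$. There exists $C_0=C_0(\mu,E_0)$ such that, with $\beta=\exp(-C_0W^{84})$,
\[
\ex\left(\frac{\sigma_{i+1}(T_N^E)}{\sigma_i(T_N^E)}\right)\le 2\exp(-\beta N)
\]
for all $W,N\ge1$, $1\le i\le W$ and $|E|\le E_0$. If $\int\log^+|x|\,d\mu(x)<\infty$, then
\[
\gamma_i^E-\gamma_{i+1}^E\ge\beta\quad(1\le i<2W),\qquad\text{and in particular}\qquad\gamma_W^E\ge\beta/2 .
\]
\end{theorem}

By \eqref{eq:MS}, for Bernoulli or any other compactly supported $\mu$, almost surely all eigenfunctions decay at rate at least $\exp(-CW^{84})$. For this conclusion it matters that no energy is excluded, since for singular $\mu$ a set of small Lebesgue measure could contain all the eigenvalues. Theorem~\ref{thm:main} falls well short of the conjectured polynomial bound, and for bounded densities the estimate of $\gamma_W^E$ in \cite{Bou13} is better. What is new is the bound on $\gamma_W^E$ at every energy for discrete $\mu$, and the bound on the remaining gaps for any $\mu$. We have not tried to optimize the exponent $84$.

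For the sum studied in \cite{BGV14} we can determine the true order of magnitude.

\begin{theorem}\label{thm:sum}
Let $U_n$ be i.i.d.\ real symmetric matrices, independent of the potential, with $\ex\log^+\norm{S_1}<\infty$. Let $\delta,p\in(0,1]$ be such that $\mu(\{x:|x-v|\ge\delta\})\ge p$ for all $v\in\R$. Then for every $E\in\R$,
\[
\gamma_1^E+\ldots+\gamma_W^E\ge 10^{-5}p\,\delta^2\,W .
\]
\end{theorem}

Such $\delta$ and $p$ exist for every non-degenerate $\mu$. If the $S_n$ are bounded uniformly in $W$, then so is $\gamma_1^E$, and the order $W$ cannot be improved.

We turn to the proof of Theorem~\ref{thm:main}. For an invertible matrix $g$ let $\rho(g)=\sigma_2(g)/\sigma_1(g)$. The ratio in the theorem is then $\rho(\Ext^iT_N^E)$. As in \cite{Bou13}, we look for rare stretches of potential that act as barriers. The difficulty is that the potential between two barriers may cancel their effect, which is what a Wegner estimate would rule out. We use instead the following statement, in which the distribution of the barrier is ours to design.

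\begin{theorem}\label{thm:position}
Let $a\ne b$ be real and let $E_0>0$. There exists $C=C(a,b,E_0)$ with the following property. For all $1\le i\le W$ and $|E|\le E_0$ there are $n\le CW^{41}$, $\eps\in[\exp(-CW^{36}),1/100]$, and a probability distribution on the $\{a,b\}$-valued potentials on $[1,n]\times[1,W]$, such that $s=\Ext^iT_n^E$ satisfies $\rho(s)\le\eps^{11}$ almost surely and
\[
\pr(\norm{sv}<2\eps\norm{s})\le\frac1{100},\qquad\pr(\norm{s^tv}<2\eps\norm{s})\le\frac1{100}
\]
for every decomposable unit vector $v\in\Ext^i\R^{2W}$.
\end{theorem}

Without bounds on $n$ and $\eps$, families of this kind come from the theory of proximal semigroups \cite{GM89,AMS95}. The point is that $n$ is polynomial in $W$, although $\Ext^i\R^{2W}$ may have exponential dimension and only two values of the potential are available. We first find a potential, constant in the vertical direction, whose transfer matrix $T$ has eigenvalues of well separated moduli. By convexity, all but polynomially many powers of $T$ bring a given subspace close to a span of eigenvectors of $T$. Changing the potential at one site then moves it towards a span that expands faster. After polynomially many such moves it has nearly reached the fastest span, wherever it started.

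The paper is organized as follows. Sections~\ref{sec:layered} and~\ref{sec:position} prove Theorem~\ref{thm:position}. In Section~\ref{sec:pivot} we show, by Gou\"ezel's pivoting method, that such barriers are rarely cancelled. Section~\ref{sec:sum} is independent of the others and contains the proof of Theorem~\ref{thm:sum}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}.

\section{Layered Potentials}\label{sec:layered}

In this section and the next, $C$ and $c$ denote positive constants that depend only on $a,b,E_0$. A \emph{word} of length $n$ is the matrix $T_n^E$ of an $\{a,b\}$-valued potential. It is \emph{layered} if the potential does not depend on the vertical coordinate. Layered potentials are also the basis of the barriers in \cite{Bou13}.

The matrix $U$ has eigenvalues $2\cos\frac{\pi k}{W+1}$ and orthonormal eigenvectors $\varphi_k(y)=\sqrt{2/(W+1)}\sin\frac{\pi ky}{W+1}$, $k=1,\ldots,W$. The numbers $z_k=E+2\cos\frac{\pi k}{W+1}$ lie in $\mathcal J=[-E_0-2,E_0+2]$, and
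\begin{equation}\label{eq:modes}
|z_k-z_l|\ge cW^{-2}\quad(k\ne l),\qquad|\varphi_k(1)|\ge cW^{-3/2}.
\end{equation}
By a \emph{pattern} we mean a non-empty product $w(z)$ of the matrix functions
\[
A(z)=\begin{bmatrix}a-z&-1\\1&0\end{bmatrix},\qquad B(z)=\begin{bmatrix}b-z&-1\\1&0\end{bmatrix}.
\]
With respect to the planes spanned by $(\varphi_k,0)$ and $(0,\varphi_k)$, the layered words are exactly the matrices $\bigoplus_kw(z_k)$. A pattern is \emph{hyperbolic at $z$} if $|\tr w(z)|>2$.

\begin{lemma}\label{lem:zariski}
Let $z\in\R$. Any finite collection of non-zero linear functionals on the $2\times2$ matrices is simultaneously non-zero at $w(z)$ for some pattern $w$. Moreover, some pattern is hyperbolic at $z$.
\end{lemma}

\begin{proof}
The Zariski closure of the semigroup $\{w(z)\}$ is a group. It contains $AB^{-1}$ and $A^{-1}B$, which are non-trivial upper and lower unipotent matrices, so it is $SL_2$. This is an irreducible variety spanning the $2\times2$ matrices, and the first claim follows. If all the traces $\tr(w(z)w'(z))$ were bounded, the semigroup would be bounded, because it spans. Its closure would then be a compact group containing $AB^{-1}$, which is impossible.
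\end{proof}

The next lemma will let us join patterns at many energies at once.

\begin{lemma}\label{lem:connector}
Given $N$ triples $(z,x,y)$, with $z\in\mathcal J$ and $x,y\in\R^2$ unit vectors, there is a pattern $w$ of length at most $CN$ such that $|y^tw(z)x|\ge e^{-CN}$ for each of them.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:zariski} and compactness we can cover $\mathcal J$ by finitely many compact intervals $\mathcal J_1,\ldots,\mathcal J_r$ and find patterns $h_j,g_j$ such that, for all $z\in\mathcal J_j$, $h_j$ is hyperbolic and the four entries of $g_j$ in a continuous eigenbasis of $h_j$ are non-zero.

Let $z\in\mathcal J_j$ and $x,y\ne0$. For all but $C$ values of $m$, one of the two coordinates of $h_j^mx$ in the eigenbasis exceeds the other by a prescribed constant factor. The same is true of $y^th_j^{m'}$. For such $m,m'$, one of the four terms in the expansion of $y^th_j^{m'}g_jh_j^mx$ dominates, and
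\[
|y^th_j^{m'}g_jh_j^mx|\ge c\,\|y^th_j^{m'}\|\,\|h_j^mx\|\ge e^{-C(m+m')}\norm x\norm y .
\]
Now let $w=\prod_{j=1}^rh_j^{m_j'}g_jh_j^{m_j}$, with the exponents independent and uniform in $\{1,\ldots,C'N\}$. For a triple with $z\in\mathcal J_j$, condition on all exponents except $m_j,m_j'$. The bound above shows that $|y^tw(z)x|\ge e^{-CC'N}$, except with probability $2C/(C'N)$. For $C'$ large, a union bound finishes the proof.
\end{proof}

Let $L_w(z)\ge0$ denote the logarithm of the spectral radius of $w(z)$.

\begin{lemma}\label{lem:separation}
There are patterns $w_1,\ldots,w_r$, depending only on $a,b,E_0$, such that for all $z,z'\in\mathcal J$,
\[
\max_jL_{w_j}(z)\ge c,\qquad\max_j|L_{w_j}(z)-L_{w_j}(z')|\ge c|z-z'| .
\]
\end{lemma}

\begin{proof}
By compactness it is enough to treat $z$ near a given point $z_*$, with $z'\in\mathcal J$ arbitrary. We first work at $z_*$. Let $h_0$ be hyperbolic, and let $\Pi_0$ be its spectral projection on the expanding line. Choose a pattern $g$ with $\tr(g\Pi_0)$, $\tr(g\Pi_0A)$ and $\tr(g\Pi_0B)$ all non-zero. For large $l$ the pattern $h=gh_0^l$ is hyperbolic, and its expanding projection $\Pi$ is close to $g\Pi_0/\tr(g\Pi_0)$. Hence $\tr(\Pi A)$ and $\tr(\Pi B)$ are non-zero. For some $n$, therefore, the seven patterns
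\[
h,\qquad h^{n+j}A,\qquad h^{n+j}B,\qquad j=0,1,2,
\]
satisfy $L_w\ge c$ on a neighborhood of $z_*$.

Let $\tau_w=(\tr w)^2$. For $G\in\{A,B\}$, the sequence $x_m=\tau_{h^mG}$ satisfies
\[
x_m=x_{m+3}-(\tau_h-1)(x_{m+2}-x_{m+1})
\]
identically in $z$, since it is a combination of $\lambda^{2m},1,\lambda^{-2m}$ whenever $h$ has distinct eigenvalues $\lambda^{\pm1}$. Thus $\tau_A-\tau_B=(a-b)(a+b-2z)$ is a fixed polynomial in the $\tau_w$ of our seven patterns, and $|z-z'|\le C\max_w|\tau_w(z)-\tau_w(z')|$. Finally, for $z$ near $z_*$,
\[
|\tau_w(z)-\tau_w(z')|\le C|L_w(z)-L_w(z')| .
\]
Indeed, either $w$ is hyperbolic at $z'$, and then $\tau_w=4\cosh^2L_w$ at both points, or $L_w(z')=0$ while $L_w(z)\ge c$.
\end{proof}

We write $\bar j=2W+1-j$.

\begin{proposition}\label{prop:structure}
There are an integer $2\le Q\le CW^5$, layered words $T,D$ of length at most $Q$, and a matrix $u$ such that $uT$ is a word of the same length as $T$, for which the following holds. After a change of basis $X$ with $\norm{X^{\pm1}}\le e^Q$:
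\begin{enumerate}[(a)]
\item $T=\diag(\lambda_1,\ldots,\lambda_{2W})$, with $|\lambda_j|\ge e|\lambda_{j+1}|$ and $\lambda_{\bar j}=\lambda_j^{-1}$;
\item $|D_{jl}|\ge e^{-Q}$ if $l\in\{j,\bar j\}$, and $D_{jl}=0$ otherwise;
\item $u=I+xy^t$, with $|x_j|,|y_j|\ge e^{-Q}$ for all $j$;
\item $T^{\pm1}$, $D^{\pm1}$ and $u^{\pm1}$ have norms at most $e^Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta=C'W$, with $C'$ large, and let $w_1,\ldots,w_r$ be as in Lemma~\ref{lem:separation}. Choose $n_1,\ldots,n_r$ independently and uniformly in $\{1,\ldots,N\}$, and put $\ell_0=0$ and $\ell_k=\sum_jn_jL_{w_j}(z_k)$. By Lemma~\ref{lem:separation} and \eqref{eq:modes}, $\pr(|\ell_k-\ell_l|\le\Delta)\le CW^2\Delta/N$ for $k\ne l$. So with $N=CW^4\Delta$ we can fix the $n_j$ in such a way that $\ell_0,\ldots,\ell_W$ are $\Delta$-separated.

By triangularization, $e^{nL_{w_j}}\le\|w_j^n\|\le Cne^{nL_{w_j}}$. We join $w_1^{n_1},\ldots,w_r^{n_r}$ one after another. At each junction we apply Lemma~\ref{lem:connector} to the top singular vectors of the two factors $g',g''$, and insert a pattern $w$ with $\norm{g''wg'}\ge e^{-CW}\norm{g''}\norm{g'}$ at all the $z_k$. The resulting pattern $g$ has length at most $CN$, and
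\[
\bigl|\log\norm{g(z_k)}-\ell_k\bigr|\le C(W+\log N)\le\Delta/10 .
\]
Write $g(z_k)=\norm{g(z_k)}\xi_k\zeta_k^t+O(\norm{g(z_k)}^{-1})$ with unit vectors $\xi_k,\zeta_k$. Lemma~\ref{lem:connector} gives a pattern $w$ of length at most $CW$ such that, for all $k$,
\[
|\zeta_k^tw(z_k)\xi_k|\ge e^{-CW},\qquad|(wg)_{21}(z_k)|\ge e^{-CW}\norm{g(z_k)}^{-1}.
\]
Let $T$ be the layered word of $wg$. By the first inequality, $\log|\tr(wg)(z_k)|$ is within $\Delta/5$ of $\ell_k$. Hence the numbers $0,L_{wg}(z_1),\ldots,L_{wg}(z_W)$ are $1$-separated. We take as a basis the unit eigenvectors of the blocks $(wg)(z_k)$, ordered by the moduli of the eigenvalues. This gives (a), and the vectors with indices $j,\bar j$ belong to the same block. The spectral projections of each block have norm at most $C\norm T$, so $\norm{X^{\pm1}}\le e^{CN}$.

For (b), apply Lemma~\ref{lem:connector} to the $4W$ pairs consisting of a basis vector and a normalized dual basis vector from the same block.

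Switching the value of the potential at the site $y=1$ of the last column multiplies $T$ on the left by
\[
u=I\pm(b-a)\begin{bmatrix}\delta_1\\0\end{bmatrix}\begin{bmatrix}0&\delta_1^t\end{bmatrix},
\]
where $\delta_1$ is the first standard vector of $\R^W$. Let $f,f'\in\R^2$ be the two unit eigenvectors of the $k$-th block. The coordinate of $(\delta_1,0)$ along $f$ is $\pm\varphi_k(1)f'_2/\det(f,f')$, and the value of the functional $(0,\delta_1^t)$ on $f$ is $\varphi_k(1)f_2$. Since $|f_2|,|f_2'|\ge|(wg)_{21}(z_k)|/(3\norm T)$, both have modulus at least $e^{-CN}$. Now (c) and (d) hold with $Q=CN$.
\end{proof}

\section{Words in General Position}\label{sec:position}

Here we prove Theorem~\ref{thm:position}. Until the last step we work in the basis of Proposition~\ref{prop:structure}, which we declare to be orthonormal. We fix $1\le i\le W$ and use the same letter for a matrix and for its $i$-th exterior power. With $R=WQ$, the operators $T^{\pm1},D^{\pm1},u^{\pm1}$ on $\Ext^i\R^{2W}$ have norms at most $e^R$.

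The basis vectors $e_I$ of $\Ext^i\R^{2W}$ are indexed by the $i$-element subsets of $\{1,\ldots,2W\}$. We have $Te_I=\lambda_Ie_I$, where $\lambda_I=\prod_{j\in I}\lambda_j$, and we set $\chi(I)=\log|\lambda_I|\in[-R,R]$. Two sets are \emph{adjacent} if one is obtained from the other by exchanging one element. By Proposition~\ref{prop:structure},
\begin{equation}\label{eq:adjacent}
|\chi(I)-\chi(J)|\ge1\quad\text{and}\quad|u_{JI}|\ge e^{-2Q}\qquad\text{for adjacent }I,J .
\end{equation}
The second bound holds because the minor $u_{JI}$ equals $\pm x_ky_l$ when $J=(I\setminus\{l\})\cup\{k\}$. Let $I_0=\{1,\ldots,i\}$ and $I_1=\{1,\ldots,i-1,i+1\}$. Then
\begin{equation}\label{eq:top}
\chi(I_0)\ge\chi(I_1)+1\ge\chi(I)+2\qquad\text{for }I\ne I_0,I_1 .
\end{equation}

Put $t=50R^2$. We say that $v\ne0$ is \emph{concentrated at $I$} if $\norm{v-v_Ie_I}\le e^{-t}|v_I|$. The following lemma is the only place where decomposability is used, and it is what keeps the lengths polynomial.

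\begin{lemma}\label{lem:power}
If $v\ne0$ is decomposable, then for all but $CR^3$ integers $m$ the vector $T^mv$ is concentrated at some $I$.
\end{lemma}

\begin{proof}
The function $F(m)=\max_I(\log|v_I|+m\chi(I))$, $m\in\R$, is convex with slopes in $[-R,R]$. Fix an integer $m$, let $I$ attain the maximum, and put $w=T^mv$. The subspace represented by $w$ is the graph of a matrix $Z$ over the coordinate subspace indexed by $I$. Up to sign, the entries of $Z$ are the ratios $w_J/w_I$ with $J$ adjacent to $I$. If they are all at most $e^{-2t}$ in modulus, then
\[
\norm w^2/|w_I|^2=\det(1+Z^tZ)\le\exp(W^2e^{-4t})\le1+e^{-2t},
\]
and $w$ is concentrated at $I$. Otherwise $|w_J|\ge e^{-2t}|w_I|$ for some adjacent $J$, and \eqref{eq:adjacent} gives
\[
F(m+4t)+F(m-4t)-2F(m)\ge4t-2t=2t .
\]
So the slope of $F$ increases by at least $1/2$ on $[m-4t,m+4t]$. At most $4R$ such intervals can be disjoint. Hence there are at most $4R(16t+1)$ exceptional integers.
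\end{proof}

The minor $u_{I_0I_0}$ may vanish, in which case $u$ pushes $e_{I_0}$ away. The word $D$ serves to repair this.

\begin{lemma}\label{lem:kick}
One of the matrices $K=u$ and $K=uT^{10R}D$ satisfies
\[
|K_{I_0I_0}|\ge e^{-30R^2}\quad\text{and}\quad|K_{I_0I_1}|\ge e^{-30R^2}.
\]
\end{lemma}

\begin{proof}
If $|u_{I_0I_0}|\ge e^{-30R^2}$, then $K=u$ works by \eqref{eq:adjacent}. Otherwise let $K=uT^{10R}D$. For $I\in\{I_0,I_1\}$,
\[
K_{I_0I}=u_{I_0I_0}\lambda_{I_0}^{10R}D_{I_0I}+\sum_{J\ne I_0}u_{I_0J}\lambda_J^{10R}D_{JI},
\]
and the first term has modulus at most $e^{-19R^2}$. The set $I$ contains at most one element of each pair $\{j,\bar j\}$. So $D_{JI}\ne0$ exactly when $J$ arises from $I$ by replacing some of its elements $j$ with $\bar j$, and then $|D_{JI}|\ge e^{-R}$. Among these sets $J\ne I_0$, the function $\chi$ is maximized, with a margin of at least $1$, by $J_*=(I_0\setminus\{i\})\cup\{\bar i\}$ if $I=I_0$, and by $J_*=I_1$ if $I=I_1$. In both cases $J_*$ is adjacent to $I_0$. Therefore the sum has modulus at least
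\[
|\lambda_{J_*}|^{10R}\left(e^{-3R}-4^We^{2R}e^{-10R}\right)\ge e^{-14R^2},
\]
which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:climb}
Let $k=4R$ and $N=C_1R^4$, with $C_1$ a large integer constant. Let $m_0,\ldots,m_k$ be independent and uniform in $\{N+1,\ldots,2N\}$, and put
\[
G=KT^{m_k}uT^{m_{k-1}}\cdots uT^{m_1}uT^{m_0}.
\]
Then $\norm{G^{\pm1}}\le e^{CR^6}$, and for every decomposable $v$,
\[
\pr\left(|(Gv)_{I_0}|\ge e^{-CR^6}\norm v\right)\ge\frac{99}{100}.
\]
\end{proposition}

\begin{proof}
The matrix $G$ is a product of at most $CR^5$ factors $T,D,u$, which gives the first claim. For $v\neq 0$ let $v_0=T^{m_0}v$ and $v_{j+1}=T^{m_{j+1}}uv_j$. These vectors are decomposable. By Lemma~\ref{lem:power}, outside an event of probability $(k+1)CR^3/N\le1/100$, each $v_j$ is concentrated at some set $I(j)$. Assume that this is the case.

If $J$ is adjacent to $I(j)$, then \eqref{eq:adjacent} gives $|(uv_j)_J|\ge e^{-4R}\norm{uv_j}$. Since $I(j+1)$ indexes the largest coordinate of $v_{j+1}$, it follows that
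\[
\chi(I(j+1))\ge\chi(J)-4R/m_{j+1}\ge\chi(J)-1/2 .
\]
If $I(j)\ne I_0$ we can choose $J$ with $\chi(J)\ge\chi(I(j))+1$, so $\chi$ increases by at least $1/2$. Hence $I(j)=I_0$ for some $j\le4R$. If $I(j)=I_0$ we choose $J=I_1$, and \eqref{eq:top} shows that $I(j+1)\in\{I_0,I_1\}$. If $I(j)=I_1$, then $I(j+1)=I_0$. Consequently $I(k)\in\{I_0,I_1\}$.

Since $\norm K\le e^{12R^2}$ and $t=50R^2$, Lemma~\ref{lem:kick} yields
\[
|(Gv)_{I_0}|=|(Kv_k)_{I_0}|\ge\tfrac14e^{-30R^2}\norm{v_k}\ge e^{-CR^6}\norm v.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:position}]
The matrices $T^t,D^t,u^t$ also have properties (a)--(d) of Proposition~\ref{prop:structure}. Applying Proposition~\ref{prop:climb} to them, we get a random matrix
\[
G'=T^{m_0'}uT^{m_1'}\cdots uT^{m_k'}K',\qquad K'\in\{u,\,DT^{10R}u\},
\]
whose transpose satisfies the conclusions of that proposition. Let $C_2$ be a large integer, define $M$ by $M+\sum_j(m_j+m_j')=C_2R^6$, and consider $G'T^MG$. Every factor $u$ in this product has a factor $T$ on its right, so the product is a word. Its length $n\le CC_2QR^6$ is not random.

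By \eqref{eq:top}, $T^M=\lambda_{I_0}^M(e_{I_0}e_{I_0}^t+O(e^{-M}))$. We now return to the original basis, which distorts norms on $\Ext^i\R^{2W}$ by a factor of at most $e^R$. The exterior power of our word takes the form
\[
s=\lambda_{I_0}^M\left(\xi\zeta^t+O(e^{-M+CR^6})\right),\qquad e^{-CR^6}\le\norm\xi,\norm\zeta\le e^{CR^6}.
\]
For every decomposable unit vector $v$, each of $|\zeta^tv|$ and $|\xi^tv|$ is at least $e^{-CR^6}$ with probability at least $99/100$. Here $C$ does not depend on $C_2$. The theorem follows by taking $\eps=e^{-C_3R^6}$ with $C_3$ large, and then $C_2$ large in terms of $C_3$. The stated bounds on $n$ and $\eps$ hold because $Q\le CW^5$ and $R\le CW^6$.
\end{proof}

\section{Products with Random Insertions}\label{sec:pivot}

The argument of this section is a version of the pivoting technique of Gou\"ezel \cite{Gou22}, which was carried over to matrix products by P\'eneau \cite{Pen24}. We give a full proof, since we need constants that do not depend on the dimension.

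For invertible $g,h$ let $\alpha(g,h)=\norm{gh}/(\norm g\norm h)$. Since $\rho(g)=\|\Ext^2g\|/\norm g^2$,
\begin{equation}\label{eq:rho}
\rho(gh)\le\rho(g)\rho(h)/\alpha(g,h)^2 .
\end{equation}
If $g,s,h$ have norm one, then replacing $s$ by its best rank one approximation shows that $\bigl|\norm{gsh}-\norm{gs}\norm{sh}\bigr|\le3\rho(s)$. This is the basic step of the avalanche principle \cite{GS01}. It gives
\begin{equation}\label{eq:three}
\alpha(g,sh)\ge\alpha(g,s)-\frac{3\rho(s)}{\alpha(s,h)},\qquad
\alpha(gs,h)\ge\alpha(s,h)-\frac{3\rho(s)}{\alpha(g,s)} .
\end{equation}

\begin{proposition}\label{prop:pivot}
Let $\mathcal G$ be a group of matrices, $0<\eps\le1/100$, and $\nu$ a probability measure on $\{s\in\mathcal G:\rho(s)\le\eps^{10}\}$. Assume that for every $h\in\mathcal G$,
\[
\nu\{s:\alpha(s,h)<\eps\}\le\frac1{100},\qquad\nu\{s:\alpha(h,s)<\eps\}\le\frac1{100}.
\]
Let $h_0,\ldots,h_l\in\mathcal G$ be fixed, and let $s_j,s_j'$ be independent with law $\nu$. Then
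\[
\ex\rho(h_0\,s_1s_1'h_1\cdots s_ls_l'h_l)\le(3/5)^l .
\]
\end{proposition}

\begin{proof}
We multiply by the factors $s_js_j'h_j$ one at a time. At each stage we keep the product in the form $B_0\,p_1B_1\cdots p_mB_m$, where the \emph{pivots} $p_k$ are some of the $s_j$ and, for $1\le k\le m$,
\begin{equation}\label{eq:invariant}
\alpha(B_{k-1},p_k)\ge\eps,\qquad\rho(B_k)\le\eps^8,\qquad\alpha(p_k,B_k)\ge\eps/2+\rho(B_k)^{1/2}.
\end{equation}
Initially $m=0$ and $B_0=h_0$. At step $j$ we check whether
\begin{equation}\label{eq:tests}
\alpha(B_m,s_j)\ge\eps,\qquad\alpha(s_j,s_j'h_j)\ge\eps,\qquad\alpha(s_j',h_j)\ge\eps .
\end{equation}
If so, we add $p_{m+1}=s_j$ and $B_{m+1}=s_j'h_j$, and \eqref{eq:invariant} holds by \eqref{eq:rho}.

If \eqref{eq:tests} fails and $m=0$, we absorb the new factor into $B_0$. If it fails and $m\ge1$, let $Y_k$ be the product of everything to the right of $p_k$, the new factor included. We test the inequality $\alpha(p_k,Y_k)\ge\eps$ for $k=m,m-1,\ldots$, and stop at the first success or at $k=1$. We then replace $B_{k-1}$ by $B_{k-1}p_kY_k$, so that $k-1$ pivots remain.

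Let us check \eqref{eq:invariant} after this operation. We may assume $k\ge2$, so that the last test succeeded. Put $B=B_{k-1}$ and $Y=p_kY_k$. Then $\rho(Y)\le\eps^8$ by \eqref{eq:rho}, and $\alpha(B,Y)\ge\eps-3\eps^9\ge\eps/2$ by \eqref{eq:three}. Hence $\rho(BY)\le4\eps^6\rho(B)\le\rho(B)/4$, and
\[
\alpha(p_{k-1},BY)\ge\alpha(p_{k-1},B)-\frac{6\rho(B)}{\eps}\ge\frac\eps2+\frac12\rho(B)^{1/2}\ge\frac\eps2+\rho(BY)^{1/2}.
\]

Next we estimate the number of pivots. As long as $s_j$ is a pivot, the procedure has used its value only through the first two inequalities in \eqref{eq:tests}, and these involve no other pivot. Replacing it by any other matrix satisfying them does not change the course of the procedure. So, given the positions of the current pivots and all the other factors used so far, the pivots are independent, and each has the law $\nu$ conditioned on a set of measure at least $98/100$. When $p_k$ is tested, $Y_k$ is already known, so the test fails with conditional probability at most $1/98$. Also, \eqref{eq:tests} fails with conditional probability at most $3/100$. Therefore each step multiplies $\ex2^{-m}$ by at most
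\[
\frac12+\frac3{100}\sum_{r\ge1}2^r\,98^{1-r}\le\frac35 .
\]

It remains to show that the product has $\rho\le2^{-m}$. Write its factors as $F_0,\ldots,F_{2m}$ and let $G_r=F_0\cdots F_r$. By \eqref{eq:invariant}, $\alpha(F_r,F_{r+1})\ge\eps/2$, and $\rho(F_r)\le\eps^8$ for $r\ge1$. Induction with \eqref{eq:three} gives $\alpha(G_r,F_{r+1})\ge\eps/2-12\eps^7\ge\eps/4$. Then \eqref{eq:rho} yields $\rho(G_{r+1})\le16\eps^6\rho(G_r)\le\rho(G_r)/2$.
\end{proof}

\section{Lower Bound for the Sum of the Exponents}\label{sec:sum}

To prove Theorem~\ref{thm:sum} we average the unitary action of the transfer matrices on $L^2$. This idea goes back to Furstenberg \cite{Fur63}, and it was made quantitative for $W=1$ by Shubin, Vakilian and Wolff \cite{SVW98}. Our observation is that over two steps the average is, up to unitary factors, a tensor power of the operator for $W=1$.

For symplectic $g$ let $\pi(g)f=f\circ g^{-1}$. For symmetric $S$ let
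\[
n(S)=\begin{bmatrix}I&S\\0&I\end{bmatrix},\qquad J=\begin{bmatrix}0&-I\\I&0\end{bmatrix},
\]
so that the one-step transfer matrix is $n(S_k-E)J$. On $L^2(\R^2)$ define $\mathcal A=\int\pi(n(v))\,d\mu(v)$ and $\mathcal K=\mathcal A\,\pi(J)\mathcal A$.

\begin{lemma}\label{lem:norm}
We have $\norm{\mathcal K}^2\le1-p\delta^2/3600$.
\end{lemma}

\begin{proof}
Let $\norm f=1$ and $\theta=1-\norm{\mathcal Kf}^2$, and put $g=\mathcal Af$ and $g'=\pi(J)g$. Then
\[
\int\norm{\pi(n(v))f-g}^2d\mu(v)=1-\norm g^2\le\theta .
\]
So the integrand is at most $\theta$ at some $v$, and at most $\theta/p$ at some $v'$ with $|v'-v|\ge\delta$. It follows that $\norm{\pi(n(v'-v))g-g}\le2\sqrt{\theta/p}$. Iterating this $\lceil2/\delta\rceil$ times, we find $\tau$ with $|\tau|\ge2$ and
\[
\norm{\pi(n(\pm\tau))g-g}\le\eta:=6\delta^{-1}\sqrt{\theta/p}.
\]
The cone $\mathcal C=\{(x,y):|x|<|y|\}$ and its images under $n(\pm\tau)$ are pairwise disjoint. Hence $\norm g_{L^2(\mathcal C)}\le3^{-1/2}+\eta$. The same bound holds for $g'$, because
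\[
\int\norm{\pi(n(v))g'-\mathcal Kf}^2d\mu(v)=\norm g^2-\norm{\mathcal Kf}^2\le\theta .
\]
Up to a null set, $J$ exchanges $\mathcal C$ with its complement. Therefore
\[
1-\theta\le\norm g^2\le2(3^{-1/2}+\eta)^2 .
\]
This forces $\eta\ge1/10$ or $\theta\ge1/20$. In both cases $\theta\ge p\delta^2/3600$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Let $V_k=\diag(V_{(k,1)},\ldots,V_{(k,W)})$. Since the matrices $n(S)$ commute,
\[
T_2^E=n(-U_2-E)\,\bigl[n(V_2)Jn(V_1)\bigr]\,n(-U_1-E)J .
\]
The bracket acts independently on the $W$ coordinate planes, so its average in the representation $\pi$ is $\mathcal K^{\otimes W}$ on $L^2(\R^{2W})=L^2(\R^2)^{\otimes W}$. By independence, $\norm{\ex\pi(T_{2N}^E)}\le\norm{\mathcal K}^{WN}$.

Let $f$ be the normalized multiple of $\exp(-|v|^2/2)$. For symplectic $g$, a Gaussian integration gives
\[
\langle f,\pi(g)f\rangle=\prod_{i=1}^W\frac2{\sigma_i(g)+\sigma_i(g)^{-1}}\ge\prod_{i=1}^W\sigma_i(g)^{-1}.
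\]
By Jensen's inequality, $\ex\sum_{i\le W}\log\sigma_i(T_{2N}^E)\ge-WN\log\norm{\mathcal K}$. Dividing by $2N$ and using Lemma~\ref{lem:norm}, we get $\gamma_1^E+\ldots+\gamma_W^E\ge p\delta^2W/14400$.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

What is left is to find the barriers of Theorem~\ref{thm:position} inside the i.i.d.\ potential.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the differentiation theorem for measures, $\mu$-almost every $x$ satisfies $\inf_{0<r\le1}r^{-1}\mu([x-r,x+r])>0$. Since $\mu$ is not a point mass, we can fix two distinct points $a,b$ with this property. From now on the constants may depend on $\mu$ and $E_0$.

Fix $i$ and $E$, and let $n,\eps$ be given by Theorem~\ref{thm:position}. Draw a potential from the distribution provided there. Then replace each of its values $x\in\{a,b\}$, independently, by a sample from $\mu$ conditioned on $[x-r,x+r]$. Let $\tilde\nu$ be the law of the resulting potential, and let $\nu$ be the law of the corresponding matrix $\Ext^iT_n^E$.

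The replacement changes $s=\Ext^iT_n^E$ by at most $re^{CnW}$, while $\norm s\ge1$. We choose $r=\eps^{11}e^{-CnW}$. Then $\rho(s)\le\eps^{10}$ for $\nu$-almost every $s$. Moreover, for every decomposable unit vector $v$, each of the events $\norm{sv}<\eps\norm s$ and $\norm{s^tv}<\eps\norm s$ has $\nu$-measure at most $1/100$. The top singular vectors of an exterior power can be chosen decomposable. Hence $\nu$ satisfies the assumptions of Proposition~\ref{prop:pivot}, with $\mathcal G=\{\Ext^ig:g\in GL_{2W}(\R)\}$.

By the choice of $a$ and $b$,
\[
\mu^{\otimes nW}\ge q\tilde\nu,\qquad q=(cr)^{nW}\ge\exp(-CW^{84}).
\]
Divide $[1,N]$ into $\lfloor N/2n\rfloor$ blocks of length $2n$ and a remainder. The i.i.d.\ potential can be generated as follows. Each block is independently marked with probability $q^2$. On a marked block the potential has the law $\tilde\nu\otimes\tilde\nu$, and on an unmarked block it has the complementary law. Given the marks and the potential outside the marked blocks, $\Ext^iT_N^E$ is a product of the form considered in Proposition~\ref{prop:pivot}, with $l$ equal to the number of marks. Therefore
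\[
\ex\left(\frac{\sigma_{i+1}(T_N^E)}{\sigma_i(T_N^E)}\right)\le\ex\,(3/5)^l=\left(1-\tfrac25q^2\right)^{\lfloor N/2n\rfloor}\le2\exp\left(-\frac{q^2N}{5n}\right).
\]
Since $q^2/(5n)\ge\exp(-C_0W^{84})$, this is the first assertion. Under the moment assumption, Jensen's inequality and the limit $N\to\infty$ give $\gamma_i^E-\gamma_{i+1}^E\ge\beta$ for $i\le W$. The remaining claims follow from $\gamma_{2W+1-i}^E=-\gamma_i^E$.
\end{proof}

\begin{thebibliography}{SVW98}

\bibitem[AMS95]{AMS95}
H.~Abels, G.~A. Margulis, and G.~A. Soifer, Semigroups containing proximal linear maps, \emph{Israel J. Math.} 91 (1995), 1--30.

\bibitem[BGV14]{BGV14}
I.~Binder, M.~Goldstein, and M.~Voda, On the sum of the non-negative Lyapunov exponents for some cocycles related to the Anderson model, arXiv:1408.0538.

\bibitem[BGV15]{BGV15}
I.~Binder, M.~Goldstein, and M.~Voda, On fluctuations and localization length for the Anderson model on a strip, \emph{J. Spectr. Theory} 5 (2015), 193--225.

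\bibitem[Bou13]{Bou13}
J.~Bourgain, A lower bound for the Lyapounov exponents of the random Schr\"odinger operator on a strip, \emph{J. Stat. Phys.} 153 (2013), 1--9.

\bibitem[Dro26]{Dro26}
R.~Drogin, Quantitative Furstenberg theory for large transfer matrices, arXiv:2608.22543.

\bibitem[Fur63]{Fur63}
H.~Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963), 377--428.

\bibitem[GM89]{GM89}
I.~Ya. Goldsheid and G.~A. Margulis, Lyapunov indices of a product of random matrices, \emph{Russian Math. Surveys} 44 (1989), no.~5, 11--71.

\bibitem[GS01]{GS01}
M.~Goldstein and W.~Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001), 155--203.

\bibitem[Gou22]{Gou22}
S.~Gou\"ezel, Exponential bounds for random walks on hyperbolic spaces without moment conditions, \emph{Tunis. J. Math.} 4 (2022), 635--671.

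\bibitem[KLS90]{KLS90}
A.~Klein, J.~Lacroix, and A.~Speis, Localization for the Anderson model on a strip with singular potentials, \emph{J. Funct. Anal.} 94 (1990), 135--155.

\bibitem[MS22]{MS22}
D.~Macera and S.~Sodin, Anderson localisation for quasi-one-dimensional random operators, \emph{Ann. Henri Poincar\'e} 23 (2022), arXiv:2110.00097.

\bibitem[P\'en24]{Pen24}
A.~P\'eneau, Limit theorems for a strongly irreducible product of independent random matrices under optimal moment assumptions, preprint, 2024.

\bibitem[Sch04]{Sch04}
H.~Schulz-Baldes, Perturbation theory for Lyapunov exponents of an Anderson model on a strip, \emph{Geom. Funct. Anal.} 14 (2004), 1089--1117.

\bibitem[SVW98]{SVW98}
C.~Shubin, R.~Vakilian, and T.~Wolff, Some harmonic analysis questions suggested by Anderson--Bernoulli models, \emph{Geom. Funct. Anal.} 8 (1998), 932--964.

\end{thebibliography}

\end{document}
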